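\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Rot}{\mathscr{R}}
\newcommand{\ra}{\mathsf{a}}
\newcommand{\rb}{\mathsf{b}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Rotational symmetry and genus determine the Lawson surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

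\begin{abstract}
We prove that a closed embedded minimal surface in the round three-sphere is congruent to the Lawson surface $\xi_{m-1,k-1}$ if it has the same genus and is invariant under the group $\Z_m\times\Z_k$ of rotations about two polar great circles. In particular this confirms a conjecture of Kapouleas and Wiygul. We also prove that $\xi_{g,1}$ is the only closed embedded minimal surface of genus $g\ge2$ invariant under a rotation of order $g+1$ about a great circle.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background and discussion of the results}
$\phantom{ab}$
\nopagebreak

Lawson's surfaces $\xi_{m-1,k-1}$ \cite{Lawson} were the first closed embedded minimal surfaces of genus at least two to be found in the round three-sphere $\Sph^3$. Many other examples are now available (see for instance \cite{KPS,KKMS}), but a classification is known only in genus zero, by Almgren \cite{Almgren}, and in genus one, by Brendle \cite{Brendle}.

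In higher genus the Lawson surfaces have been characterized under symmetry assumptions. Let $m\ge3$ and $k\ge2$. Kapouleas and Wiygul \cite[Theorem 4.5]{KW} proved that $\xi_{m-1,k-1}$ is determined by its genus and by a group $\mathscr G$ of order $8mk$, which is its full symmetry group when $m\neq k$. Kusner, L\"u, and Wang \cite{KLW} replaced $\mathscr G$ by three of its subgroups of index two. All these groups contain half-turns about great circles lying on the surface, which reduce the question to a Plateau problem for a geodesic quadrilateral. Kapouleas and Wiygul conjectured \cite[Remark 4.6]{KW} that the reflection subgroup $\mathscr G^{\mathbf\Sigma}$ of order $4mk$, which contains no such half-turns, also suffices. More recently Espinar and P\'erez \cite{EP} characterized $\xi_{2,1}$ by its genus and a dihedral group of order eight, and indicated an analogue for $\xi_{g,1}$. Their groups again contain half-turns about circles on the surface.

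In this article we prove two characterizations which assume neither reflections nor circles on the surface.
\begin{itemize}
\item Theorem \ref{T:main}: a closed embedded minimal surface of genus $(m-1)(k-1)$ which is invariant under rotations of orders $m$ and $k$ about two polar great circles is congruent to $\xi_{m-1,k-1}$.
\item Theorem \ref{T:one}: a closed embedded minimal surface of genus $g\ge2$ which is invariant under a single rotation of order $g+1$ about a great circle is congruent to $\xi_{g,1}$.
\end{itemize}
The group in Theorem \ref{T:main} has index eight in $\mathscr G$, and it is contained in $\mathscr G^{\mathbf\Sigma}$ and in the three groups of \cite{KLW}. The theorem therefore implies the conjecture above, as well as the characterizations among minimal surfaces in \cite{KW,KLW}. Theorem \ref{T:one} implies the statement for $g\ge3$ in \cite[Remark 1.3]{EP}. It also shows that $\xi_{2,1}$ is the only example of genus two with a symmetry of order three.

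To prove Theorem \ref{T:main} we observe that the quotient of the surface is a sphere with four branch points, so that its conformal type is a cross-ratio $\tau$. We study the least energy $\Lambda(\tau)$ of equivariant maps to $\Sph^3$. Each surface under consideration realizes this least energy, and the minimizer is unique up to isometry (Section \ref{S:maps}). We then show that $\Lambda$ has a saddle wherever the minimizer is conformal, and that for topological reasons there is at most one saddle (Section \ref{S:moduli}). The uniqueness of the minimizer is in the spirit of Montiel and Ros \cite{MR} and El Soufi and Ilias \cite{ESI}. Related ideas are the eigenvalue computation of Choe and Soret \cite{CS}, the equivariant eigenvalue optimization in \cite{KKMS}, and the comparison of area and energy by Ejiri and Micallef \cite{EM}.

Theorem \ref{T:one} is reduced to Theorem \ref{T:main} by an eigenvalue estimate which forces the hyperelliptic involution to be a symmetry. The estimate (Section \ref{S:spin}) adapts Zhao's spinorial proof of the Lawson conjecture \cite{Zhao}. His argument uses that a minimal torus has no umbilics. The new point is that in our situation the rotation removes the poles which the umbilics would otherwise produce.

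\subsection*{Notation and conventions}
$\phantom{ab}$
\nopagebreak

We regard $\Sph^3$ as the unit sphere of $\C^2$ with coordinates $(z,w)$, and we set
\begin{equation}
\begin{gathered}
C:=\{w=0\},\qquad C^\perp:=\{z=0\},\qquad \Rot:=\langle\ra,\rb\rangle\simeq\Z_m\times\Z_k,\\
\ra(z,w):=(e^{2\pi i/m}z,w),\qquad \rb(z,w):=(z,e^{2\pi i/k}w).
\end{gathered}
\end{equation}
The only fact we use about $\xi_{m-1,k-1}$ is that, suitably positioned, it is an $\Rot$-invariant closed embedded minimal surface of genus $(m-1)(k-1)$ \cite{Lawson}.

A closed embedded minimal surface in $\Sph^3$ is connected \cite{Frankel} and has two sides. For an oriented minimal immersion $X$ we write $N$ for the unit normal, $A$ for the shape operator, $\pm\kappa$ for the principal curvatures, and $J$ for the rotation by $\pi/2$ in the tangent planes. Then
\[
\Delta X+2X=0,\qquad dN=-dX\circ A,\qquad K=1-\kappa^2 .
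\]
Both $A$ and $JA$ are symmetric, trace-free, and divergence-free. The second fundamental form is the real part of a holomorphic quadratic differential, which we call the Hopf differential of $X$.

\section{The quotient surfaces}

\subsection*{The model surfaces and their moduli}
$\phantom{ab}$
\nopagebreak

\begin{definition}[The surfaces $R_\tau$]
For $m,k\ge2$ and $\tau\in\C\setminus\{0,1\}$, let $R_\tau$ be the compact Riemann surface
\[
x^m=\zeta,\qquad y^k=\frac{\zeta-1}{\zeta-\tau}.
\]
We let $\Rot$ act on $R_\tau$ by $\ra(x,y)=(e^{2\pi i/m}x,y)$ and $\rb(x,y)=(x,e^{2\pi i/k}y)$.
\end{definition}

The quotient $R_\tau/\Rot$ is the $\zeta$-sphere. The fixed points of $\ra$ lie over $0,\infty$ and those of $\rb$ over $1,\tau$. An invariant holomorphic quadratic differential descends to one with at most simple poles at these four points, so it is a multiple of
\begin{equation}\label{E:q}
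q_\tau:=\frac{d\zeta^2}{\zeta(\zeta-1)(\zeta-\tau)} .
\end{equation}
On $R_\tau$ this vanishes to order $m-2$ at the fixed points of $\ra$, to order $k-2$ at those of $\rb$, and nowhere else.

Any smooth invariant metric on $R_\tau$ makes it equivariantly conformal to some $R_{\tau'}$, where $\tau'$ is the new cross-ratio of the four labelled branch points. We call $\tau'$ the \emph{modulus} of the metric. By the Ahlfors--Bers theorem \cite{AB}, the modulus is a $C^1$ function of the parameters in a smooth family of metrics. If the Beltrami coefficient is $t\mu+O(t^2)$, its derivative at $t=0$ is a fixed nonzero multiple of $\int\mu\, q_\tau$.

Fix a smooth invariant conformal metric $h$ on $R_\tau$. Let $\Tcal$ be the real plane of symmetric trace-free endomorphism fields $\sigma$ with $h(\sigma\cdot,\cdot)=\re(c\,q_\tau)$ for some $c\in\C$. For small $\sigma\in\Tcal$ set $h_\sigma:=h((I+\sigma)^{-1}\cdot,\cdot)$. To first order the Beltrami coefficient of $h_\sigma$ is a fixed nonzero multiple of $\overline{c\,q_\tau}/h$. Hence \emph{the modulus of $h_\sigma$ defines a chart $\Tcal\to\C$ near $\sigma=0$}. The Dirichlet energy of a map $\Phi$ with respect to $h_\sigma$ is
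\begin{equation}\label{E:energy}
E_\sigma(\Phi)=\frac12\int\frac{\langle(I+\sigma)\nabla\Phi,\nabla\Phi\rangle}{\sqrt{\det(I+\sigma)}},
\end{equation}
where the right-hand side is computed with $h$. We write $E=E_0$.

\subsection*{Symmetric minimal surfaces}
$\phantom{ab}$
\nopagebreak

Suppose that a nontrivial rotation about a great circle $C'$ preserves a closed embedded minimal surface $S$. If $C'\subset S$, the rotation preserves the tangent planes along $C'$, so it has order two and exchanges the sides of $S$. Otherwise it fixes a point off $S$, so it preserves the sides and the orientation of $S$. In that case it fixes the normal at each point of $S\cap C'$. Hence $S$ meets $C'$ orthogonally, and the direction of $N$ alternates along $C'$. The count in the next lemma is similar to the one in \cite[Section 3]{KLW}.

\begin{lemma}[Two rotations]\label{L:two}
Let $m\ge3$, $k\ge2$, and let $S$ be an $\Rot$-invariant closed embedded minimal surface of genus $(m-1)(k-1)$. Then $S$ meets $C$ and $C^\perp$ orthogonally, in $2m$ and $2k$ points respectively, and $S$ is equivariantly biholomorphic to some $R_\tau$.
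\end{lemma}

\begin{proof}
Since $m\ge3$ we have $C^\perp\not\subset S$. Suppose that $C\subset S$. Then $k=2$, and $\rb$ exchanges the sides of $S$ while acting antipodally on $C^\perp$. So $n:=\#(S\cap C^\perp)$ is twice an odd number. The Riemann--Hurwitz formula reads
\[
4-2m=m\,\chi(S/\langle\ra\rangle)-n(m-1).
\]
This gives $n\le4$, hence $n=2$ and $m\,\chi(S/\langle\ra\rangle)=2$, which is impossible.

Therefore $\Rot$ preserves the sides of $S$, and $S$ meets $C$ in $n_1m$ points and $C^\perp$ in $n_2k$ points, with $n_1,n_2$ even. If $g'$ is the genus of $S/\Rot$, the Riemann--Hurwitz formula becomes
\[
2g'+n_1\Big(1-\frac1k\Big)+n_2\Big(1-\frac1m\Big)=4-\frac2k-\frac2m .
\]
If $g'\ge1$, this forces $n_1=n_2=0$ and then $2<2g'<4$. So $g'=0$. Since $S$ is connected and the quotient is simply connected, $\Rot$ is generated by stabilizers of points of $S$. Thus $n_1,n_2>0$, and so $n_1=n_2=2$.

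Because the normal alternates along the axes, the local monodromies of $S\to S/\Rot$ are $\ra,\ra^{-1},\rb,\rb^{-1}$. Place the corresponding points at $0,\infty,1,\tau$. An abelian branched cover of the sphere is determined by its local monodromies, so $S\simeq R_\tau$.
\end{proof}

\begin{lemma}[One rotation]\label{L:one}
Let $k\ge3$ and let $S$ be a $\rb$-invariant closed embedded minimal surface of genus $k-1$. Then $S$ meets $C$ orthogonally in four points, and $S$ is $\rb$-equivariantly biholomorphic to some $R_\tau$ with $m=2$. Its Hopf differential is a nonzero multiple of $q_\tau$.
\end{lemma}

\begin{proof}
We have $4-2k=k\,\chi(S/\langle\rb\rangle)-n(k-1)$, where $n=\#(S\cap C)$ and $\chi(S/\langle\rb\rangle)\le2$ are both even. Thus $n\le4$. The values $n=0$ and $n=2$ would give $\chi=4/k-2$ and $\chi=2/k$, which are not even integers. So $n=4$ and the quotient is a sphere.

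Two of the branch points have monodromy $\rb$ and two have monodromy $\rb^{-1}$. Some M\"obius involution exchanges the two points of each pair, so in a suitable coordinate $x$ the pairs are $\pm1$ and $\pm\sqrt\tau$. Hence $S\simeq R_\tau$. The $\rb$-invariant holomorphic quadratic differentials form a line, which contains $q_\tau$, and $S$ is not totally geodesic.
\end{proof}

\section{Equivariant harmonic maps}\label{S:maps}

\subsection*{Two lemmas on phases}
$\phantom{ab}$
\nopagebreak

The first lemma is a length--area argument.

\begin{lemma}[Solutions with few zeros]\label{L:flow}
Let a finite group $\Gamma$ act faithfully by orientation-preserving isometries on a closed connected surface $S$, with $S/\Gamma$ a sphere. Let $f_0:S\to\C$ solve $\Delta f_0+2f_0=0$ and transform by a character of $\Gamma$. Suppose that $f_0$ has at most $|\Gamma|$ zeros, all nondegenerate. Then $\int|df|^2\ge2\int|f|^2$ for every $f\in H^1(S,\C)$ which transforms by the same character.
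\end{lemma}

\begin{proof}
Write $f_0=re^{i\alpha}$. The smooth form $r^2d\alpha=\im(\bar f_0\,df_0)$ is invariant and coclosed. Since $S/\Gamma$ is a sphere, $*\,r^2d\alpha=dF$ for a smooth invariant function $F$. By density we may assume that $f$ is smooth and vanishes near the zeros of $f_0$. Set $v=f/r$. The regular level curves of $F$ are tangent to $\nabla\alpha$, so $\alpha$ is a parameter on them. From $\Delta r=(|d\alpha|^2-2)r$ and the coarea formula we obtain
\[
\int\big(|df|^2-2|f|^2\big)=\int r^2\big(|dv|^2-|v|^2|d\alpha|^2\big)
\ge\int_\R dt\int_{\{F=t\}}\big(|\partial_\alpha v|^2-|v|^2\big)\,|d\alpha| .
\]
Each regular level curve covers a Jordan curve $\gamma$ in $S/\Gamma$. Around the image of a zero $p$ of $f_0$ the closed form $d\alpha$ has period $\pm2\pi/|\Gamma_p|$, where $\Gamma_p$ is the stabilizer. By hypothesis the absolute values of these periods add up to at most $2\pi$. Computing on both sides of $\gamma$ we find $0<\Theta:=|\int_\gamma d\alpha|\le\pi$. Now $ve^{-i\alpha}=f/f_0$ is invariant, hence $\Theta$-periodic in $\alpha$. The Fourier frequencies of $v$ are therefore $1+2\pi j/\Theta$ with $j\in\Z$. All of them have absolute value at least $1$, so the inner integral is nonnegative.
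\end{proof}

For the rest of this section and in Section \ref{S:moduli} we fix $m\ge3$ and $k\ge2$. A map $Z:R_\tau\to\C^n$ is \emph{of type $\ra$} if $Z\circ\ra=e^{2\pi i/m}Z$ and $Z\circ\rb=Z$. Type $\rb$ is defined symmetrically. Thus a map $(z,w):R_\tau\to\C^2$ is equivariant exactly when $z$ is of type $\ra$ and $w$ is of type $\rb$.

\begin{lemma}[Reduction to one complex component]\label{L:phase}
Let $Z:R_\tau\to\C^n$ be smooth and of type $\ra$, and set $U=Z/|Z|$ where $Z\ne0$. There is a Lipschitz function $f:R_\tau\to\C$ of type $\ra$ with $|f|=|Z|$ and $|df|\le|dZ|$ almost everywhere, which also satisfies the following.
\\ (i) Almost everywhere on $\{Z\neq0\}$ we have $|df|^2\le\big|d|Z|\big|^2+|Z|^2|dU|_{\rm op}^2$, where $|\cdot|_{\rm op}$ is the operator norm.
\\ (ii) Along closed curves in $\{Z\ne0\}$ the functions $f$ and $x$ have the same winding number.
\\ The same holds for type $\rb$, with $y$ in place of $x$.
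\end{lemma}

\begin{proof}
Assume first that $Z\ne0$ on $R^\circ:=\{x\ne0,\infty\}$. Let $\theta:=d\arg x=\frac1m\,d\arg\zeta$. For a piecewise smooth path $\gamma$ in $R^\circ$, let $\ell(\gamma)$ be the length of $U\circ\gamma$. Both $\theta$ and $\ell$ are invariant. Fix $p_0\in R^\circ$ with trivial stabilizer. We claim that
\begin{equation}\label{E:loops}
\ell(\gamma)\ge\int_\gamma\theta\qquad\text{whenever both endpoints of $\gamma$ lie in $\Rot p_0$.}
\end{equation}
After a small perturbation, $\gamma$ projects to a loop in $\C\setminus\{0,1,\tau\}$ with finitely many self-intersections, and this loop decomposes into Jordan curves. On each of them $\int\theta\in\{0,\pm2\pi/m\}$. When the integral is nonzero, a lift of the curve joins some $p$ to $\ra^{\pm1}\rb^jp$. Its image under $U$ then joins $U(p)$ to $e^{\pm2\pi i/m}U(p)$, and these points are at spherical distance $2\pi/m$. Summing proves \eqref{E:loops}.

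Following the construction of the Ma\~n\'e potential in weak KAM theory, we define
\[
\beta(p):=\inf\Big\{\ell(\gamma)-\int_\gamma\theta\ :\ \gamma\text{ runs from $\Rot p_0$ to $p$}\Big\}.
\]
This function is invariant, and it is finite by \eqref{E:loops}. For any path $\gamma$ from $p$ to $p'$ we have $\beta(p')-\beta(p)+\int_\gamma\theta\le\ell(\gamma)$. So $\beta$ is locally Lipschitz and $|d\beta+\theta|\le|dU|_{\rm op}$ almost everywhere. The function $f:=|Z|e^{i\beta}x/|x|$, extended by zero, has all the required properties.

In general we apply this to $Z_\varepsilon:=(Z,\varepsilon x/(1+|x|^2))$. The resulting functions are uniformly Lipschitz, and we take a uniform subsequential limit as $\varepsilon\to0$. Both (i) and (ii) persist, because $Z_\varepsilon/|Z_\varepsilon|\to(U,0)$ in $C^1_{\rm loc}(\{Z\ne0\})$. For type $\rb$ we replace $x,m,\zeta$ by $y,k,(\zeta-1)/(\zeta-\tau)$.
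\end{proof}

\subsection*{Minimizers}
$\phantom{ab}$
\nopagebreak

\begin{definition}[The least energy]
Let $\Lambda(\tau)$ be the infimum of $E(\Phi)$ over the equivariant maps $\Phi\in H^1(R_\tau,\Sph^3)$. A map attaining it is called a \emph{minimizer}.
\end{definition}

Such maps exist: for example, normalize $(x/(1+|x|^2),\,y/(1+|y|^2))$. The class is weakly closed, so minimizers exist. They are nonconstant because $\Rot$ fixes no point of $\Sph^3$, so $\Lambda>0$. By averaging test functions over $\Rot$ we see that a minimizer $\Phi$ is weakly harmonic, and it is therefore smooth \cite{Helein}. It satisfies $\Delta\Phi+V\Phi=0$ with $V:=|d\Phi|^2$. We set
\[
Q(Z):=\int\big(|dZ|^2-V|Z|^2\big).
\]
Item (ii) below is related to the multiplicity bounds for Aharonov--Bohm ground states in \cite{HHOO}.

\begin{lemma}[Properties of minimizers]\label{L:min}
Let $\Phi=(z,w)$ be a minimizer on $R_\tau$.
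\\ (i) $Q\ge0$ on functions of type $\ra$ and on functions of type $\rb$.
\\ (ii) If $Z:R_\tau\to\C^n$ is of type $\ra$ or $\rb$ and $Q(Z)=0$, then the values of $Z$ span a real subspace of dimension at most two.
\\ (iii) Every minimizer on $R_\tau$ equals $T\circ\Phi$ for some $T\in O(2)\times O(2)$.
\end{lemma}

\begin{proof}
(i) Let $f$ be smooth and of type $\ra$, and let $\Phi_t:=(z,tf,w)/\sqrt{1+t^2|f|^2}$, a map to $\Sph^5$. Applying Lemma \ref{L:phase} to its first two components gives an equivariant map to $\Sph^3$ with no more energy. Hence
\[
2E(\Phi)\le2E(\Phi_t)=2E(\Phi)+t^2Q(f)+O(t^4),
\]
and $Q(f)\ge0$. Type $\rb$ is treated in the same way.

(ii) By (i), $Z$ solves $\Delta Z+VZ=0$, so it is smooth. We may assume $Z\not\equiv0$. With $f$ and $U$ as in Lemma \ref{L:phase} we have
\[
0\le Q(f)\le Q(Z)-\int_{\{Z\neq0\}}|Z|^2\big(|dU|^2-|dU|_{\rm op}^2\big).
\]
So $dU$ has rank at most one. If $dU\equiv0$, then $Z$ takes values in a line on some open set. Otherwise, on some open set, $U=c(s)$ for a unit speed spherical curve $c$ and a function $s$ with $ds\ne0$. The equation for $Z$ shows that
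\[
\dv(|Z|^2\nabla U)=|Z|^2|ds|^2c''+\dv(|Z|^2\nabla s)\,c'
\]
is parallel to $c$. Since $c'$ is orthogonal to $c$ and $c''$, it follows that $c''$ is parallel to $c$, so $c$ is an arc of a great circle. In both cases $Z$ takes values in a real plane on an open set, and then everywhere by unique continuation.

(iii) If $(z',w')$ is a minimizer, then $Q(z')+Q(w')=2\Lambda(\tau)-\int V=0$, so $Q(z')=Q(w')=0$ by (i). The real span of the values of $(z,z')$ is invariant under multiplication by $e^{2\pi i/m}$, which is not real. So this span is a complex subspace, and by (ii) it is at most a complex line. At a fixed point of $\rb$ we have $w=w'=0$ and $|z|=|z'|=1$. Hence $z'=cz$ with $|c|=1$, and consequently $|w'|=|w|$.

Let $W$ be the real span of the values of $(w,w')$, so that $\dim W\le2$. The quadratic form $|w|^2-|w'|^2$ vanishes on these values, and we claim that it vanishes on $W$. Otherwise $\dim W=2$ and the values lie in the union of two lines. By unique continuation they would then lie in one line, a contradiction. So $W$ is the graph of a linear isometry between real subspaces of $\C$, which extends to an element of $O(2)$.
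\end{proof}

\begin{lemma}[Conformal minimizers]\label{L:conf}
A weakly conformal minimizer $X=(z,w)$ is a minimal immersion with equivariant unit normal, and its Hopf differential is a nonzero multiple of $q_\tau$. If $\Psi:R_\tau\to\R^4$ is equivariant and $Q(\Psi)=0$, then the components of $\Psi$ are real linear combinations of those of $X$.
\end{lemma}

\begin{proof}
The map $X$ is a branched minimal immersion. We recall (see \cite{GOR}) that $N$ extends smoothly across the branch points. Moreover, in a holomorphic coordinate $s$ centered at any point $p$,
\[
X=X(p)+\re(vs^j)+O(|s|^{j+1}),
\]
where $j\ge1$ and $v\ne0$ is isotropic and orthogonal to $X(p)$ and $N(p)$. The normal is equivariant because $\Rot$ preserves the orientations of $R_\tau$ and $\Sph^3$. It is therefore not constant. So $X$ lies in no hyperplane through the origin, and the Hopf differential is a nonzero multiple of $q_\tau$. The last assertion now follows by applying Lemma \ref{L:min}(ii) to $(z,\Psi_1)$ and $(w,\Psi_2)$, where $\Psi=(\Psi_1,\Psi_2)$.

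The Hopf differential vanishes at branch points, so these can occur only at fixed points of $\ra$ or $\rb$. Let $p$ be fixed by $\ra$, the other case being symmetric. Then $X(p)$ and $N(p)$ span the $w$-plane, so $z$ has winding number $\pm j$ around $p$. Apply Lemma \ref{L:phase} to $Z=z$. The resulting map $(f,w)$ is a minimizer, so $f$ differs from $z$ by an element of $O(2)$, by Lemma \ref{L:min}(iii). By Lemma \ref{L:phase}(ii), $f$ has winding number $\pm1$ around $p$. Hence $j=1$.
\end{proof}

\section{The least energy as a function of the modulus}\label{S:moduli}

\begin{lemma}[Degenerations]\label{L:ends}
$\Lambda$ extends to a continuous function $\C\cup\{\infty\}\to[0,\infty]$ with $\Lambda(1)=0$ and $\Lambda(0)=\Lambda(\infty)=\infty$.
\end{lemma}

\begin{proof}
Continuity on $\C\setminus\{0,1\}$ follows from \eqref{E:energy}. A circle $|\zeta|=r$ with $r$ strictly between $1$ and $|\tau|$ lifts to paths joining $p$ to $\ra\rb^{\pm1}p$. The isometries $\ra\rb^{\pm1}$ move every point of $\Sph^3$ by a definite distance. The Cauchy--Schwarz inequality on these circles therefore gives $\Lambda(\tau)\ge c\,\big|\log|\tau|\big|$ with $c=c(m,k)>0$.

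Now let $\varepsilon:=|\tau-1|$ be small. Let $\rho$ equal $0$ for $|\zeta-1|\le\varepsilon^{1/2}$, equal $\pi/2$ for $|\zeta-1|\ge\varepsilon^{1/4}$, and be affine in $\log|\zeta-1|$ in between. The map $\Phi:=(\cos\rho\;x/|x|,\ \sin\rho\;y/|y|)$ is equivariant, and
\[
|d\Phi|^2=|d\rho|^2+\cos^2\!\rho\,|d\arg x|^2+\sin^2\!\rho\,|d\arg y|^2 .
\]
The integrals of the three terms are $O(1/|\log\varepsilon|)$, $O(\varepsilon^{1/2})$, and $O(\varepsilon)$.
\end{proof}

\begin{definition}[Saddles]
We call $\tau\in\C\setminus\{0,1\}$ a \emph{saddle} if two regular $C^1$ arcs cross transversally at $\tau$ and, away from $\tau$, we have $\Lambda<\Lambda(\tau)$ on one of them and $\Lambda>\Lambda(\tau)$ on the other. We call these the \emph{descending} and \emph{ascending} arcs.
\end{definition}

\begin{lemma}[Conformal minimizers give saddles]\label{L:saddle}
If $R_\tau$ admits a weakly conformal minimizer $X$, then $\tau$ is a saddle.
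\end{lemma}

\begin{proof}
By Lemma \ref{L:conf} we may take $h$ to be the metric induced by $X$. Then $V=2$, $\Lambda(\tau)=\Area(X)$, and $\Tcal$ is spanned by $A$ and $JA$.

For small $s\neq0$ the parallel maps $X_s:=\cos s\,X+\sin s\,N$ are equivariant immersions with
\[
\Area(X_s)=\int(\cos^2s-\kappa^2\sin^2s)<\Area(X).
\]
If $\tau_s$ is the modulus of the metric induced by $X_s$, then $\Lambda(\tau_s)\le\Area(X_s)<\Lambda(\tau)$. This metric agrees with $h_{2sA}$ to first order in $s$. So $\tau_s$ is a descending arc, tangent to $A$ in our chart.

We claim that $\sigma=tJA$ is an ascending arc. For each component $X_i$ of $X$, the field $JA\nabla X_i=-J\nabla N_i$ is divergence-free. Hence
\begin{equation}\label{E:stress}
\int\langle JA\nabla X_i,\nabla f\rangle=0\qquad\text{for all }f\in H^1 .
\end{equation}
Let $\Phi$ be an equivariant $H^1$ map to $\Sph^3$. Write $\Phi=\Phi_0+\Phi_1$, where $\Phi_0$ lies in the kernel of $Q$ on equivariant $\R^4$-valued maps and $\Phi_1$ is $L^2$-orthogonal to this kernel. By Lemma \ref{L:min}(i) and the discreteness of the spectrum, $Q(\Phi_1)\ge\delta\int|d\Phi_1|^2$ for a fixed $\delta>0$. By Lemma \ref{L:conf} and \eqref{E:stress},
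\[
\int\langle(I+tJA)\nabla\Phi,\nabla\Phi\rangle-2\Area(X)=Q(\Phi_1)+t\int\langle JA\nabla\Phi_1,\nabla\Phi_1\rangle ,
\]
which is nonnegative if $|t|\max\kappa\le\delta$. For small $t\neq0$ we have $0<\det(I+tJA)=1-t^2\kappa^2<1$ outside a finite set. Since $\Phi$ is not constant, \eqref{E:energy} gives $E_{tJA}(\Phi)>\Area(X)$. Taking $\Phi$ to be a minimizer of $E_{tJA}$ proves the claim.
\end{proof}

\begin{corollary}[No local extrema]\label{C:noext}
$\Lambda$ has no local maximum and no local minimum in $\C\setminus\{0,1\}$.
\end{corollary}

\begin{proof}
Let $\tau$ be a local extremum and $\Phi$ a minimizer on $R_\tau$. For $\sigma\in\Tcal$ set $L_\Phi(\sigma):=\frac12\int\langle\sigma\nabla\Phi,\nabla\Phi\rangle$, so that
\[
E_{t\sigma}(\Phi)=E(\Phi)+tL_\Phi(\sigma)+O(t^2)E(\Phi).
\]
At a local minimum we have $E_{t\sigma}(\Phi)\ge E(\Phi)$ for small $t$, so $L_\Phi=0$.

At a local maximum let $\Phi_t$ minimize $E_{t\sigma}$, with $t>0$ small. Then $E_{t\sigma}(\Phi_t)\le\Lambda(\tau)\le E(\Phi_t)$. It follows that $L_{\Phi_t}(\sigma)\le O(t)$ and $E(\Phi_t)\to\Lambda(\tau)$ as $t\downarrow0$. A subsequence therefore converges strongly in $H^1$ to a minimizer $\Phi'$ with $L_{\Phi'}(\sigma)\le0$. By Lemma \ref{L:min}(iii), $L_{\Phi'}=L_\Phi$. Since $\sigma$ is arbitrary, again $L_\Phi=0$.

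As $\Phi$ is harmonic and equivariant, the trace-free part of its pull-back metric is the real part of an invariant holomorphic quadratic differential. It thus corresponds to an element of $\Tcal$, and $L_\Phi=0$ forces it to vanish. So $\Phi$ is weakly conformal, and $\tau$ is a saddle by Lemma \ref{L:saddle}. This is a contradiction.
\end{proof}

\begin{lemma}[Uniqueness of the saddle]\label{L:unique}
There is at most one saddle.
\end{lemma}

\begin{proof}
We work on the Riemann sphere. Let $0<c<\infty$. Each component of $\{\Lambda<c\}$ contains a local minimum, which must be $1$ by Lemma \ref{L:ends} and Corollary \ref{C:noext}. So $\{\Lambda<c\}$ is connected. Similarly each component of $\{\Lambda>c\}$ contains $0$ or $\infty$.

Let $\tau$ be a saddle and $c=\Lambda(\tau)$. Joining the two halves of the descending arc within $\{\Lambda<c\}$, we obtain a Jordan curve $\gamma_\tau\subset\{\Lambda<c\}\cup\{\tau\}$ which agrees with that arc near $\tau$. The two halves of the ascending arc lie on opposite sides of $\gamma_\tau$, hence in different components of $\{\Lambda>c\}$. One of these components contains $0$ and the other contains $\infty$. Therefore $\gamma_\tau$ separates $0$ from $\infty$, while $\{\Lambda>c\}\cup\{\tau\}$ is connected and contains both points.

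Suppose that $\tau\neq\tau'$ are saddles with $\Lambda(\tau)\le\Lambda(\tau')$. Then the connected set $\{\Lambda>\Lambda(\tau')\}\cup\{\tau'\}$ contains $0$ and $\infty$ but misses $\gamma_\tau$. This is a contradiction.
\end{proof}

\section{An eigenvalue estimate}\label{S:spin}

This section is needed only for Theorem \ref{T:one}. We assume given a surface $S$ as in Lemma \ref{L:one}. By \eqref{E:q}, $\kappa$ vanishes only at the four points of $S\cap C$, and near each of them it is comparable to the distance raised to the power $k-2$. We use the strict form of the Choi--Wang inequality (\cite{CW}, \cite[Theorem 5.1]{Survey}): \emph{the first positive eigenvalue of $-\Delta$ on a closed embedded minimal surface in $\Sph^3$ satisfies $\lambda_1>1$}.

\subsection*{Spinors on the surface}
$\phantom{ab}$
\nopagebreak

Let $\Sigma$ be the spinor bundle of the spin structure induced on $S$, and $D$ its Dirac operator. For an oriented orthonormal frame $e_1,e_2$ let $\omega$ be Clifford multiplication by $e_1\cdot e_2$, so that $Y\cdot\omega=-JY\cdot$ for tangent vectors $Y$. The eigenbundles of $\omega$ are the two chiralities. We write $(\cdot,\cdot)$ for the real $L^2$ product and $\|\cdot\|$ for its norm.

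The spinor bundle of $\Sph^3$ is trivialized by Killing spinors with either of the constants $\pm\frac12$. By the spinorial Gauss formula (see \cite{Bar98}) their restrictions satisfy $\nabla_Y\psi=\frac12(\pm JY-AY)\cdot\psi$. Multiplying them by $1\pm\omega$, as in \cite[Section 3]{Zhao}, we find that each of the four unitary connections
\[
\nabla^{\delta,\epsilon}_Y:=\nabla_Y+\tfrac12(\delta Y+\epsilon JAY)\cdot\,,\qquad\delta,\epsilon\in\{\pm1\},
\]
has a global parallel unitary frame. Its parallel spinors satisfy $D\psi=\delta\psi$.

We define the twistor operator $P$ and a bundle map $B$ by
\[
P_Y\phi:=\nabla_Y\phi+\tfrac12Y\cdot D\phi,\qquad B_Y\phi:=-\tfrac12JAY\cdot\phi .
\]
Both take values in the kernel of the Clifford contraction $T^*S\otimes\Sigma\to\Sigma$. This kernel is the sum of the line bundle of $\frac32$-differentials and its conjugate. On each of these line bundles $P^*$ is a Cauchy--Riemann operator, and so is $P$ on each chirality. The operator $P$ commutes with $\omega$ and $B$ anticommutes with it. We have $|B\phi|^2=\frac12\kappa^2|\phi|^2$, so $B$ is an isomorphism onto this kernel over $S\setminus C$. Since $JA$ is divergence-free, integration by parts gives $P^*B=B^*P$.

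The Lichnerowicz formula $D^2=\nabla^*\nabla+K/2$ and the identity $|\nabla\phi|^2=|P\phi|^2+\frac12|D\phi|^2$ give
\begin{equation}\label{E:dual}
\tfrac12\big(\|D\phi\|^2-\|\phi\|^2\big)=\|P\phi\|^2-\|B\phi\|^2 .
\end{equation}
Similarly $|\nabla^{\delta,1}\phi|^2=|P\phi-B\phi|^2+\frac12|D\phi-\delta\phi|^2$. Averaging over $\delta$ and using \eqref{E:dual} we obtain
\begin{equation}\label{E:frames}
\tfrac12\sum_{\delta=\pm1}\|\nabla^{\delta,1}\phi\|^2-\|\phi\|^2=2\,(P\phi,P\phi-B\phi).
\end{equation}
The next lemma is Zhao's estimate for the polar torus \cite[Section 5]{Zhao}, rewritten on $S$ itself.

\begin{lemma}[A gap for $P$]\label{L:gap}
If $\phi$ is smooth and $P\phi=\mu B\phi$ with $0\le\mu<1$, then $\phi=0$.
\end{lemma}

\begin{proof}
Let $\mathcal K:=\ker\nabla^{1,1}+\ker\nabla^{-1,1}$, and note that $P=B$ on $\mathcal K$. Because $P^*B=B^*P$, the quadratic form in \eqref{E:frames} is unchanged when an element of $\mathcal K$ is added to $\phi$. A nonzero spinor orthogonal to $\mathcal K$ has coefficients of mean zero in both parallel frames. Since $\lambda_1>1$, the left-hand side of \eqref{E:frames} is positive for such a spinor. So the form is positive outside $\mathcal K$. For our $\phi$ it equals $2\mu(\mu-1)\|B\phi\|^2\le0$. Hence $\phi\in\mathcal K$, so $(1-\mu)B\phi=0$ and $\phi=0$.
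\end{proof}

\subsection*{The effect of the rotation}
$\phantom{ab}$
\nopagebreak

The rotation $\rb$ lifts to an automorphism $\hat\rb$ of $\Sigma$ which preserves all the structures above. We choose the sign of the lift so that its eigenvalues on the fiber over one point of $S\cap C$ are $e^{\pm i\pi/k}$. Evaluation identifies each space $\ker\nabla^{\delta,\epsilon}$ with each fiber. So $\hat\rb$ has these same eigenvalues on all four of these spaces and on the fibers over all four points of $S\cap C$. Moreover $\hat\rb^k=-1$. Let $\mathcal E$ be the sum of the eigenspaces of $\hat\rb$, acting on sections of $\Sigma$, for the eigenvalues $e^{\pm i\pi/k}$.

\begin{lemma}[A gap for $D$]\label{L:dirac}
$\|D\phi\|\ge\|\phi\|$ for all $\phi\in\mathcal E$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{E:dual} the infimum $\mu^2$ of $\|P\phi\|^2/\|B\phi\|^2$ over $\mathcal E$ is less than $1$. Since $P$ is elliptic and $B$ is injective almost everywhere, the infimum is attained by a smooth $\phi\in\mathcal E$, which we may take to have pure chirality. It satisfies $P^*P\phi=\mu^2B^*B\phi$. By Lemma \ref{L:gap}, $\mu\neq0$, and we take $\mu>0$. Define $\phi'$ on $S\setminus C$ by $P\phi=\mu B\phi'$. Using $P^*B=B^*P$ we find that $P\phi'=\mu B\phi$ on $S\setminus C$.

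We claim that $\phi'$ is bounded. Near a point of $S\cap C$ choose a holomorphic coordinate $s$ in which $\rb$ is a rotation. Write $P\phi$, or its conjugate, as $u\,ds^{3/2}$. Since $P^*P\phi=\frac12\mu^2\kappa^2\phi$, we have $\partial_{\bar s}u=O(|s|^{2k-4})$. So the Taylor polynomial of $u$ of degree $k-3$ is holomorphic. The section $s^j\,ds^{3/2}$ is an eigenvector of $\hat\rb$ with eigenvalue $e^{\pm i\pi(2j+3)/k}$. Since $\phi\in\mathcal E$, it can occur only if $j\equiv-1$ or $j\equiv-2\pmod k$, which excludes $0\le j\le k-3$. Hence $u=O(|s|^{k-2})=O(\kappa)$, proving the claim.

A bounded solution of a Cauchy--Riemann equation with smooth right-hand side extends smoothly across isolated points. So $\phi'$ is smooth on $S$, and $P(\phi+\phi')=\mu B(\phi+\phi')$. As $\phi$ and $\phi'$ have opposite chiralities, $\phi+\phi'\ne0$. This contradicts Lemma \ref{L:gap}.
\end{proof}

The passage from $D$ to $\Delta$ in the next proof follows \cite[Section 4]{Zhao}. The same implication was obtained by Ge and Yang \cite{GY}.

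\begin{lemma}[The eigenvalue estimate]\label{L:eig}
Every $\rb$-equivariant map $\Phi\in H^1(S,\R^4)$ of mean zero satisfies $\int|d\Phi|^2\ge2\int|\Phi|^2$.
\end{lemma}

\begin{proof}
Let $f$ be a smooth real function and $H$ a harmonic vector field, and set $Y:=\nabla f+H$. We call $(f,H)$ \emph{admissible} if $JAY$ has no harmonic part. In that case, given $\epsilon=\pm1$, the Hodge decomposition provides real functions $u,v$ with
\[
\nabla u-J\nabla v+\epsilon JAY=-\nabla f .
\]
Take a $\nabla^{1,\epsilon}$-parallel spinor $\psi$ of unit length and set $\phi:=u\psi+Y\cdot\psi+v\,\omega\psi$. Since $Y$ is curl-free,
\[
D(Y\cdot\psi)=-(\dv Y)\psi-Y\cdot D\psi-2\nabla_Y\psi=-(\Delta f)\psi+\epsilon JAY\cdot\psi .
\]
It follows that $D\phi=(u-\Delta f)\psi-\nabla f\cdot\psi-v\,\omega\psi$. The spinors $\psi,e_1\cdot\psi,e_2\cdot\psi,\omega\psi$ are orthonormal over $\R$. Using $-\int u\Delta f=\int\langle\nabla u,\nabla f\rangle$ and the equation for $u,v$, we obtain
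\[
\|D\phi\|^2-\|\phi\|^2=\int\big((\Delta f)^2-2|\nabla f|^2-|H|^2\big)-2\epsilon\int\langle JAY,\nabla f\rangle .
\]
Choose $\epsilon$ so that the last term is not positive. Whenever $\|D\phi\|\ge\|\phi\|$ we conclude that
\begin{equation}\label{E:lap}
\int|H|^2\le\int\big((\Delta f)^2-2|\nabla f|^2\big).
\end{equation}

Suppose that $f$ is $\rb$-invariant. There are no nonzero invariant harmonic fields, because $S/\langle\rb\rangle$ is a sphere. So $(f,0)$ is admissible. The functions $u,v$ are invariant, so $\phi\in\mathcal E$, and \eqref{E:lap} holds by Lemma \ref{L:dirac}. Thus every nonconstant invariant eigenfunction of $-\Delta$ has eigenvalue at least $2$. This settles the first complex component of $\Phi$. If $k\ge4$, the second component is settled by Lemma \ref{L:flow} with $\Gamma=\langle\rb\rangle$ and $f_0=w$, which has four nondegenerate zeros.

It remains to treat $k=3$. By Hersch's lemma \cite{Hersch}, some conformal diffeomorphism $S/\langle\rb\rangle\to\Sph^2$ has mean zero on $S$. Its components are invariant and its degree on $S$ is $3$, so $2\Area(S)\le24\pi$.

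The only eigenvalue of $\hat\rb$ on sections other than $e^{\pm i\pi/3}$ is $-1$. Suppose that $D\phi=\nu\phi$ and $\hat\rb\phi=-\phi\ne0$. Then $\phi$ vanishes at the four points of $S\cap C$. We now argue as for B\"ar's inequality \cite{Bar92}. The Lichnerowicz formula gives
\[
\Delta|\phi|^2=2|P\phi|^2+(K-\nu^2)|\phi|^2 .
\]
Also $d|\phi|^2=2\re\langle P\phi,\phi\rangle$ and $P_{e_2}\phi=\pm\omega P_{e_1}\phi$, so that $\big|d|\phi|^2\big|^2\le2|P\phi|^2|\phi|^2$. Hence $\Delta\log|\phi|^2\ge K-\nu^2$ in the sense of distributions, as one sees by first considering $\log(|\phi|^2+\varepsilon)$. At each zero of $\phi$ the measure $\Delta\log|\phi|^2$ has mass at least $4\pi$. Integrating over $S$, which has genus two, we find
\[
\nu^2\Area(S)\ge-4\pi+16\pi=12\pi\ge\Area(S).
\]
So $|\nu|\ge1$. Together with Lemma \ref{L:dirac} this shows that $\|D\phi\|\ge\|\phi\|$ for all spinors, and \eqref{E:lap} holds for all admissible pairs.

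Taking $f=0$ in \eqref{E:lap}, we see that the map sending a harmonic field $H$ to the harmonic part of $JAH$ is injective. It is therefore surjective, so every $f$ belongs to an admissible pair. Then \eqref{E:lap} gives $\lambda_1\ge2$, which completes the proof.
\end{proof}

\section{The main theorems}

\begin{theorem}\label{T:main}
Let $m\ge3$ and $k\ge2$. If $S$ is a closed embedded minimal surface in $\Sph^3$ of genus $(m-1)(k-1)$ which is invariant under $\Rot\simeq\Z_m\times\Z_k$, then $S$ is congruent to $\xi_{m-1,k-1}$.
\end{theorem}

\begin{proof}
By Lemma \ref{L:two}, $S$ is the image of an equivariant conformal embedding $X=(z,w):R_\tau\to\Sph^3$. The functions $z$ and $w$ have respectively $2k\le mk$ and $2m\le mk$ zeros, all nondegenerate. We apply Lemma \ref{L:flow} to both, with $\Gamma=\Rot$ and the induced metric. For every equivariant map $\Phi$ to $\Sph^3$ this gives
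\[
E(\Phi)\ge\int|\Phi|^2=\Area(S)=E(X).
\]
So $X$ is a conformal minimizer, and $\tau$ is a saddle by Lemma \ref{L:saddle}. The same reasoning applies to $\xi_{m-1,k-1}$. By Lemma \ref{L:unique} both surfaces are images of minimizers on the same $R_\tau$, and so they are congruent by Lemma \ref{L:min}(iii).
\end{proof}

\begin{theorem}\label{T:one}
If $S$ is a closed embedded minimal surface in $\Sph^3$ of genus $g\ge2$ which is invariant under a rotation of order $g+1$ about a great circle, then $S$ is congruent to $\xi_{g,1}$.
\end{theorem}

\begin{proof}
Let $k=g+1$. We may assume that the rotation is $\rb$. By Lemma \ref{L:one}, $S$ is the image of a $\rb$-equivariant conformal embedding $X$ of some $R_\tau$ with $m=2$, which we equip with the induced metric. The involution $\iota(x,y):=(-x,y)$ is holomorphic, commutes with $\rb$, and preserves the Hopf differential. Set $X':=X\circ\iota$. We show that $\iota$ is an isometry by the argument of \cite{MR,ESI}.

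For $v$ in the open unit disc of $\C\times\{0\}$, the M\"obius transformation
\[
F_v(p):=v+\frac{1-|v|^2}{|p+v|^2}\,(p+v)
\]
of $\Sph^3$ commutes with $\rb$. The mean of $F_v\circ X'$ lies in $\C\times\{0\}$ and extends continuously to the closed disc, where it equals $v$ on the boundary. So it vanishes for some interior $v$. For this $v$, Lemma \ref{L:eig} gives
\[
\Area(S)\le E(F_v\circ X')=\Area(F_v\circ X').
\]
On the other hand, for a closed minimal immersion which is not totally geodesic, composition with $F_v$ strictly decreases the area when $v\neq0$ \cite{MR,ESI}. Hence $v=0$, and $X'$ attains equality in Lemma \ref{L:eig}. It follows that $\Delta X'+2X'=0$, and then $|dX'|^2=2$ because $|X'|=1$. As $X'$ is conformal, $\iota$ is an isometry.

Thus $\iota$ preserves the orientation and both fundamental forms, so $X\circ\iota=T\circ X$ for some $T\in SO(4)$. Since $S$ spans $\R^4$, $T$ commutes with $\rb$. At a fixed point $p$ of $\iota$, the map $T$ fixes $X(p)$ and $N(p)$ and acts as $-1$ on the tangent plane. So $T$ is the half-turn about a $\rb$-invariant great circle through $X(p)\notin C$. Since $k\ge3$, this circle is $C^\perp$. After exchanging $z$ and $w$, the surface $S$ satisfies the hypotheses of Theorem \ref{T:main} for the pair $(g+1,2)$.
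\end{proof}

\begin{corollary}\label{C:prime}
Suppose that $g+1$ is an odd prime. A closed embedded minimal surface in $\Sph^3$ of genus $g$ which has a symmetry of order $g+1$ is congruent to $\xi_{g,1}$. In particular $\xi_{2,1}$ is the only such surface of genus two with a symmetry of order three.
\end{corollary}

\begin{proof}
An element of $O(4)$ of odd prime order either is a rotation about a great circle or generates a free action on $\Sph^3$. The latter is impossible here, because $g+1$ does not divide the Euler characteristic $2-2g$. So Theorem \ref{T:one} applies.
\end{proof}

\begin{remark}[Counterexamples to modifications of Theorem \ref{T:main}]
In general one cannot drop a factor of $\Rot$. Let $k\ge3$, $m=k+2$, and $g=(m-1)(k-1)$. Then $k$ divides $g+1=k^2$, so a suitably positioned $\xi_{g,1}$ is $\rb$-invariant and has the same genus as $\xi_{m-1,k-1}$. The two surfaces are not congruent: by \eqref{E:q} they have $4$ and $2m+2k$ umbilics respectively. The hypothesis on the genus cannot be dropped either, as the Clifford torus $|z|=|w|$ shows.
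\end{remark}

\begin{remark}[Questions left open]
Our arguments rely on the quotient being a sphere with only four branch points. They do not decide whether $\xi_{2,1}$ is the only closed embedded minimal surface of genus two. Nor do they prove the conjecture of Karpukhin, Kusner, McGrath, and Stern \cite[Conjecture 1.20]{KKMS}, which would characterize $\xi_{g,1}$ by a particular action of two commuting reflections. The genus two theorem of \cite{EP} concerns a group with no element of order three. It neither implies nor follows from Corollary \ref{C:prime} by an inclusion of groups.
\end{remark}

\end{document}
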